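\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\U}{\mathcal{U}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\bb}{\mathbf{b}}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\hd}{hd}
\DeclareMathOperator{\Prob}{Prob}

\title{Artin groups acting on buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every Artin group acts on a Kac--Moody building, and that some chamber has trivial stabilizer. If the group is irreducible and neither spherical nor affine, its Coxeter elements act as contracting isometries. It follows that all irreducible non-spherical Artin groups are acylindrically hyperbolic, which completes the proof of a conjecture of Haettel. As a second application, we show that an Artin group is exact, and hence satisfies the Novikov conjecture, whenever its affine parabolic subgroups are exact. This applies in particular when the Coxeter group is word-hyperbolic.
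\end{abstract}

\maketitle

Let $(m_{st})$ be a Coxeter matrix on a finite set $S$. The Artin group $A$ has generators $\sigma_s$ for $s\in S$, and relations $\sigma_s\sigma_t\sigma_s\dotsm=\sigma_t\sigma_s\sigma_t\dotsm$ with $m_{st}$ letters on each side. The Coxeter group $W$ is obtained by also imposing $\sigma_s^2=1$. While $W$ comes with a quadratic space and a CAT(0) complex, no comparable geometry has been available for a general $A$. One way to look for it is the dual approach, which starts from the reflection factorizations of a Coxeter element and which motivates the work of McCammond and Paolini on quadratic spaces \cite{MP}. It has been carried out for affine groups \cite{MS,PS} and in rank three \cite{DPS}. By other methods, recent preprints of OpenAI prove the $K(\pi,1)$ conjecture \cite{O1} and solve the word problem \cite{O3} in general. They also show that some Artin groups have no geometric CAT(0) action \cite{O2}. This leaves two questions: On which non-positively curved spaces does an arbitrary Artin group act? What do such actions say about its large-scale geometry?

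In the first part of this paper, we construct an action of $A$ on a building, with a chamber whose stabilizer is trivial (Theorem~\ref{thm:building}). The building has type $W$ if all labels are $2$, $3$ or $\infty$, and its type is an unfolding of $W$ in general. It belongs to a Kac--Moody group over a field of rational functions. The group $A$ acts non-trivially on this field, so that its action on the building is semilinear.

In the second part, we prove that every irreducible non-spherical Artin group is acylindrically hyperbolic (Theorem~\ref{thm:ah}). Haettel conjectured that this holds for the central quotient of every irreducible Artin group of rank at least two \cite{Hae}. The conjecture was known for spherical groups \cite{CW}, affine groups \cite{Cal}, two-dimensional groups \cite{Vas}, and groups with some label $\infty$ \cite{KO}, among others. We treat all groups that are neither spherical nor affine with one argument, and so the conjecture holds.

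As a further application, we study exactness (Yu's property A), which implies the Novikov conjecture. It was known for spherical groups, for groups of type FC \cite{GN}, and for two-dimensional groups of hyperbolic type \cite{HH}. We reduce the problem for all Artin groups to the affine case (Theorem~\ref{thm:exact}). The conclusion is unconditional if all irreducible affine parabolic subgroups are of type $\tilde A$ or $\tilde C$. We do not settle the other affine types.

Our construction rests on the braid symmetries of Kashiwara, Kim, Oh and Park \cite{K1,K2}, and is modeled on the braid group actions on Stokes data \cite{Boa} and on sequences of flags \cite{SW}. The ideas of adding a framing vertex, filtering by layers, and comparing the top layer with a harmonic vector come from \cite{O1,O3}. There they are applied to the translates of a framing projective, and the rigidity of these objects is used. We need a connectivity theorem without any rigidity hypothesis, and we prove it in Section~\ref{sec:layers}. The results of \cite{O1,O2,O3} are used only in Corollary~\ref{cor:ah}.

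\section{Unfoldings and reflection functors}\label{sec:unfoldings}

In this section, we replace the Coxeter matrix by a graph and collect some facts on modules over its preprojective algebra.

For $T\subseteq S$, let $A_T$ and $W_T$ be the subgroups generated by $T$. The group $A_T$ is the Artin group of the corresponding submatrix \cite{vdL}, and its conjugates are the \emph{parabolic subgroups}. Let $A^+$ and $A_T^+$ be the positive monoids. An element of $W$ is also regarded as an element of $A^+$, by means of any reduced expression.

Set $a_{st}=2\cos(\pi/m_{st})$ for $s\ne t$ and $a_{ss}=0$, and let $C_T$ be the matrix $(2\delta_{st}-a_{st})_{s,t\in T}$. Inequalities between vectors are meant coordinatewise. By the Perron--Frobenius theorem, an irreducible subset $T$ is of one of three kinds. It is \emph{spherical} if $C_T$ is positive definite, or equivalently if $W_T$ is finite. Otherwise there is a vector $\delta>0$ with $C_T\delta=0$, and $T$ is \emph{affine}, or with $C_T\delta<0$, and $T$ is \emph{indefinite}.

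\begin{definition}[Unfolding]\label{def:unfolding}
An \emph{unfolding} consists of a finite graph $\Gamma$, a partition $I=\bigsqcup_{s\in S}I_s$ of its vertex set into non-empty parts, and weights $d_i>0$ for $i\in I$. We require the number $e_{ij}$ of edges between $i$ and $j$ to be at most $2$, and the following to hold.
\begin{enumerate}[(i)]
\item If $s\neq t$ and $m_{st}<\infty$, the subgraph induced on $I_s\cup I_t$ is a disjoint union of paths with $m_{st}-1$ vertices.
\item $\sum_{i\in I_s}e_{ij}d_i=a_{st}d_j$ for all $s,t\in S$ and $j\in I_t$.
\end{enumerate}
\end{definition}

By (ii), there are no edges inside $I_s$. If all labels are $2$, $3$ or $\infty$, we take $I=S$, $e_{st}=a_{st}$ and $d_s=1$. The general case is a variant of the constructions in \cite{Cri,HL}.

\begin{lemma}
An unfolding exists. If $S$ is irreducible, it can be chosen connected.
\end{lemma}

\begin{proof}
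Let $Y=\prod_e\{1,\dotsc,m_e-1\}$, where $e$ runs over the pairs $\{s,t\}$ with $3\le m_e<\infty$. Let $I_s=\{s\}\times Y$ and $d_{(s,y)}=\prod_e\sin(\pi y_e/m_e)$. For such a pair $e=\{s,t\}$, join $(s,y)$ to $(t,y')$ if $y_e-y'_e=\pm1$ and the other coordinates agree. If $m_{st}=\infty$, join $(s,y)$ to $(t,y)$ by two edges. Then (i) is clear, and (ii) is the addition formula for the sine. If $S$ is irreducible, every connected component meets every $I_s$ by (ii), and so it is again an unfolding.
\end{proof}

Fix an unfolding, connected if $S$ is irreducible. Let $W_\Gamma$ and $A_\Gamma$ be the Coxeter and Artin groups of $\Gamma$, where $0$, $1$, $2$ edges stand for the labels $2$, $3$, $\infty$. The assignment $\sigma_s\mapsto\prod_{i\in I_s}\sigma_i$ defines homomorphisms $A^+\to A^+_\Gamma$ and $A\to A_\Gamma$. Indeed, on each path in (i), both sides of the braid relation become reduced expressions of the longest element.

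Given a proper subset $J\subsetneq I$, let $\tilde\Gamma$ be obtained from $\Gamma$ by adding a \emph{framing vertex} $o$, joined by one edge to each vertex of $I\setminus J$. Set $a_{so}=\sum_{i\in I_s\setminus J}d_i$. Let $(\alpha_r)$ be the standard basis of $\R^{S\cup\{o\}}$. For $x$ in this space and $s\in S$, define
\[
(Cx)_s=2x_s-\sum_{r\in S\cup\{o\}}a_{sr}x_r,\qquad s(x)=x-(Cx)_s\,\alpha_s .
\]
The \emph{weighting} of a vector $\beta\in\R^{I\cup\{o\}}$ is the vector of $\R^{S\cup\{o\}}$ with coordinates $\sum_{i\in I_s}d_i\beta_i$ and $\beta_o$. By (ii), weighting intertwines the product of the simple reflections at $I_s$ with the map $s$. So we have an action of $W$, which is the geometric representation on $\R^S$. For $T\subseteq S$, let $\partial T$ be the set of all $r\in(S\cup\{o\})\setminus T$ such that $a_{tr}>0$ for some $t\in T$.

A \emph{module} is a finite-dimensional nilpotent module over the complex preprojective algebra of $\tilde\Gamma$. We write $\dim M$ for the weighting of its dimension vector, and $E_i$ for the simple module at the vertex $i$. Let $\soc_sM$ (resp.\ $\hd_sM$) be the largest submodule (resp.\ quotient) of $M$ supported on $I_s$.

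The reflection functor $\Sigma_i$ replaces the space $M_i$ by the kernel of the incoming map $\bigoplus_jM_j\to M_i$, where the sum is over the edges at $i$. The functor $\Sigma_i^*$ replaces it by the cokernel of the outgoing map. Let $\Sigma_s$ and $\Sigma_s^*$ be the composites over $i\in I_s$. The following properties come from \cite[Section 2]{BK}.
\begin{enumerate}[(R1)]
\item $\Sigma_s$ is left exact, and $\soc_s\Sigma_sM=0$.
\item $\dim\Sigma_sM=s(\dim M-\dim\hd_sM)$, and\\ $\dim\Sigma_s^*M=s(\dim M-\dim\soc_sM)$.
\item There are natural maps $\Sigma_s^*\Sigma_sM\to M\to\Sigma_sM$. The first is injective, and the second has kernel $\soc_sM$.
\item The functors $\Sigma_i$ satisfy the braid relations.
\end{enumerate}
By (R4), we can define $\Sigma_a=\Sigma_{s_k}\dotsm\Sigma_{s_1}$ for $a=\sigma_{s_1}\dotsm\sigma_{s_k}\in A^+$.

\begin{lemma}\label{lem:dimension}
Let $w\in W$. Then $\dim\Sigma_wM\ge w^{-1}\dim N$ for every submodule $N\subseteq M$, and equality holds for some $N$.
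\end{lemma}

\begin{proof}
We use induction on the length. Write $w=sw'$ with $w'$ shorter than $w$, so that $w'^{-1}\alpha_s\ge0$. By (R2), $\dim\Sigma_sN=s\dim N+k\alpha_s$ with $k\ge0$. Since $\Sigma_sN\subseteq\Sigma_sM$, the inequality for $w'$ gives the one for $w$.

Now choose $N'\subseteq\Sigma_sM$ with $\dim\Sigma_wM=w'^{-1}\dim N'$. Let $N$ be the image of $\Sigma_s^*N'\to\Sigma_s^*\Sigma_sM\to M$. This map is injective outside $I_s$, and $\soc_sN'=0$. Hence $\dim N=s\dim N'-k'\alpha_s$ with $k'\ge0$. Then $w^{-1}\dim N\ge w'^{-1}\dim N'$, and equality follows.
\end{proof}

The next lemma is in the spirit of the divisibility test of Brav and Thomas \cite{BT}.

\begin{lemma}\label{lem:divisor}
Let $i\in I_s$ and $a\in A^+$. If $\Sigma_aE_i=0$, then $\sigma_s$ is a left divisor of $a$.
\end{lemma}

\begin{proof}
We use induction on the length of $a$, which is positive. Suppose that $a$ starts with $\sigma_t$, where $t\ne s$. Let $w_k=tst\dotsm$ have $k$ letters, and assume that $a=w_ka_k$ for some $1\le k<m_{st}$. The module $N=\Sigma_{w_k}E_i$ is non-zero by Lemma~\ref{lem:dimension}, because $w_k^{-1}\alpha_s$ is a positive root. It is supported on $I_s\cup I_t$, and it has no socle over the last letter of $w_k$. So it contains some $E_j$ with $j\in I_r$, where $r$ is the other letter. By left exactness, $\Sigma_{a_k}E_j=0$. By induction $\sigma_r$ divides $a_k$, so $w_{k+1}$ divides $a$. Repeating this, we find that $m_{st}<\infty$ and that $a$ is divisible by $w_{m_{st}}=sts\dotsm$.
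\end{proof}

\section{Layer functions}\label{sec:layers}

In this section, we study a class of functions on $A$ that behave like convex functions, and we show that suitable sublevel sets are connected. Examples are constructed in Section~\ref{sec:building}.

\begin{definition}[Layer function]
A \emph{layer function} is a family of maps $x_l\colon A\to\R^{S\cup\{o\}}$, for $l\in\Z$, with the following properties.
\begin{enumerate}[(L1)]
\item Each $x_l(g)$ is the weighting of a non-negative integer vector. For a fixed $g$, it vanishes for all but finitely many $l$.
\item $x_l(g\sigma_s)-x_l(g)$ is a multiple of $\alpha_s$.
\item Let $T\subseteq S$, and suppose that $x_l(g)$ vanishes on $T\cup\partial T$ for all $l>L$. Then the same is true of $x_l(ga)$ for all $a\in A_T^+$. Moreover, there is a module $M$ such that $x_L(ga)=\dim\Sigma_aM$ for all $a\in A_T^+$.
\end{enumerate}
\end{definition}

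By (L1), the coordinates take only finitely many values below any given bound.

Fix a layer function and a coset $R=gA_T$. Let $X(R)$ be the following graph. Its vertices of type $t\in T$ are the cosets $hA_{T\setminus t}$ with $h\in R$, and two vertices of different types are adjacent if they intersect. This graph is connected if $|T|\ge2$. By (L2), the number $x_l(v):=x_l(h)_t$ depends only on the vertex $v=hA_{T\setminus t}$. Each vertex $u$ is itself a coset, and there is a natural map $X(u)\to X(R)$. Its image is the set of neighbors of $u$, and it preserves types, adjacency and the numbers $x_l$.

\begin{definition}[Threshold]
A \emph{threshold} for $R=gA_T$ is a pair $(L,z)$, with $L\in\Z$ and $z\in\R^{T\cup\partial T}$, such that:
\begin{enumerate}[(i)]
\item for $r\in\partial T$, we have $x_L(g)_r=z_r$, and $x_l(g)_r=0$ for all $l>L$;
\item $(Cz)_t\le0$ for all $t\in T$.
\end{enumerate}
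A vertex $v$ of type $t$ is \emph{non-positive} if $x_l(v)=0$ for all $l>L$ and $x_L(v)\le z_t$. It is \emph{negative} if, in addition, $x_L(v)<z_t$.
\end{definition}

We begin with the spherical case. Here $R$ is a lattice for the order in which $h\le h'$ means $h^{-1}h'\in A_T^+$ \cite{BS}.

\begin{lemma}\label{lem:spherical}
Let $T$ be irreducible and spherical, and fix a threshold for $R=gA_T$. Let $v$ be a negative vertex and $v'$ a non-positive vertex. If $|T|=1$, then $v=v'$. Otherwise, $v$ and $v'$ are joined by a path of non-positive vertices.
\end{lemma}

\begin{proof}
Let $\U$ be the set of all $h\in R$ such that $x_l(h)$ vanishes on $T$ for all $l>L$.

\emph{Step 1: every non-positive vertex meets $\U$.} Let $hA_{T'}$ be such a vertex, where $T'=T\setminus t$. If $h\notin\U$, let $L'>L$ be the highest layer in which $x_{L'}(h)$ does not vanish on $T'$. Apply (L3) to $T'$ and $L'$, and let $w_0$ be the longest element of $W_{T'}$. By Lemma~\ref{lem:dimension}, $x_{L'}(hw_0)=w_0\beta$, where $\beta\ge0$ vanishes on $\partial T'$. The coordinates of $w_0\beta$ in $T'$ are $\le0$, hence zero. So we can replace $h$ by $hw_0$ and repeat.

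\emph{Step 2: $\U$ is closed under meets.} Let $k$ be the meet of two elements $ka$ and $ka'$ of $\U$. Suppose that $k\notin\U$. Let $L'>L$ be the highest layer in which $x_{L'}(k)$ does not vanish on $T$, and let $M$ be given by (L3). Since $\dim M$ vanishes on $\partial T$, the part of $M$ over $T$ is a non-zero submodule. It contains some $E_i$, with $i\in I_s$ and $s\in T$. The module $\Sigma_aE_i\subseteq\Sigma_aM$ is supported over $T$, where $\Sigma_aM$ vanishes. So $\Sigma_aE_i=0$, and likewise $\Sigma_{a'}E_i=0$. By Lemma~\ref{lem:divisor}, $\sigma_s$ divides both $a$ and $a'$, which is a contradiction.

Choose elements of $v\cap\U$ and $v'\cap\U$, and let $h_0\in\U$ be their meet. Let $M$ be the module given by (L3) for $h_0$ and $L$. For $b=h_0a$ with $a\in A_T^+$, write $M_b=\Sigma_aM$. If $b=b'\sigma_s$ with $b'\ge h_0$, then $M_b$ embeds into $\Sigma_sM_b$ by (R1) and (R3). By left exactness,
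\begin{equation}\label{eq:monotone}
x_L(ba')\le x_L(b\sigma_sa')\quad\text{for all }a'\in A_T^+.
\end{equation}

Suppose that $T=\{s\}$, and set $y_n=x_L(h_0\sigma_s^n)_s-z_s$. We have $y_0+y_1\ge0$ by (R2) and the definition of a threshold, and $y_n\ge y_1$ for $n\ge1$ by \eqref{eq:monotone}. One of $v,v'$ is $h_0$. If they were different, we would have $y_0+y_n<0$ for some $n\ge1$. This proves the first statement, so assume now that $|T|\ge2$.

\emph{Step 3: convexity.} Let $\zeta$ be the vector that agrees with $x_L(h_0)$ outside $T$ and satisfies $(C\zeta)_t=0$ for $t\in T$. It is fixed by $W_T$. Let $\eta\in\R^T$ be the restriction of $\zeta-z$. Then $C_T\eta\ge0$, so $w\eta\le\eta$ for all $w\in W_T$. For $b\ge h_0$, define a finite subset of $\R^T$ by
\[
\Pi_b=\{\dim N-\zeta+w\eta\},
\]
where $w\in W_T$ and $N\subseteq M_b$ is any submodule with $M_b/N$ supported over $T$. For a linear functional $\varphi$ on $\R^T$, let $y_b(\varphi)=\max\varphi(\Pi_b)$. This function is convex and positively homogeneous.

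Let $\omega_t$ be the coordinate functionals. The points $w\omega_t$ are the vertices of the Coxeter complex of $W_T$. Sending $w\omega_t$ to $bwA_{T\setminus t}$ defines a map from this complex to $X(R)$ that preserves adjacency. By Lemma~\ref{lem:dimension},
\[
y_b(w\omega_t)=x_L(bw)_t-z_t .
\]
For a fixed $w$, the maximum is attained at the same point of $\Pi_b$ for all $t$. So $y_b$ is linear on every chamber.

Consider the convex cone $K_b=\{y_b\le0\}$. Each point of $K_b\setminus\{0\}$ lies in an open face that has a vertex in $K_b$. Therefore, if $K_b\setminus\{0\}$ is connected, any two vertices in $K_b$ are joined by an edge path whose vertices are in $K_b$. This can fail only if $K_b$ is a line.

We claim that such a line is spanned by some $\omega_r$. The differences of the points of $\Pi_b$ span a coordinate subspace $\R^{T'}$. Indeed, if $\eta\ne0$ then $T'=T$ by irreducibility. If $\eta=0$, use a composition series of the largest quotient of $M_b$ supported over $T$. On the annihilator of $\R^{T'}$, the function $y_b$ is linear. If $K_b$ is a line, its elements are constant on $\Pi_b$ and so lie in this annihilator. Since $K_b$ contains at least a half-space of the annihilator, we get $|T\setminus T'|=1$. This proves the claim.

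\emph{Step 4: shortening.} Let $u=h_0aA_{T\setminus t}$ be a non-positive vertex, and suppose that the word $a$ is not reduced. Consider its longest reduced suffix. By the exchange condition, $a=a_1\sigma_s\sigma_sw'$ in $A_T^+$, where $sw'$ is reduced. Let $b=h_0a_1\sigma_s$ and $u'=bw'A_{T\setminus t}$. By \eqref{eq:monotone}, $x_L(u')\le x_L(u)$.

The vertices $u'$ and $u$ are the images of two points $\varphi$ and $s\varphi$ of $K_b$. As $T$ is irreducible and $|T|\geq 2$, no $\omega_r$ is sent by $s$ to its opposite. So either $\varphi=s\varphi$ or $K_b$ is not a line. In both cases, a non-positive path joins $u$ to $u'$, and $u'$ is given by a shorter word.

Repeating this, we join $v$ and $v'$ to vertices that come from $K_{h_0}$. The first of them is still negative, so $K_{h_0}$ has non-empty interior and is not a line. Step 3 completes the path.
\end{proof}

\begin{theorem}[Connectivity]\label{thm:connectivity}
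Fix a threshold for a coset $R=gA_T$. Let $v$ be a negative vertex and $v'$ a non-positive vertex of $X(R)$. Then there is a path from $v$ to $v'$ whose vertices are all negative, except possibly the last one.
\end{theorem}

\begin{proof}
We use induction on $|T|$. The case $|T|=1$ is contained in Lemma~\ref{lem:spherical}.

First we show that it is enough to find a non-positive path. Suppose that such a path has an interior vertex that is not negative, and let $u$ be the first one. Then $(L,z)$ restricts to a threshold for the coset $u$. The two neighbors of $u$ on the path lift to a negative vertex and a non-positive vertex of $X(u)$. The inductive hypothesis gives a detour that removes $u$ and adds only negative vertices. After finitely many detours, the path is as required.

Suppose that $T$ is the union of two non-empty commuting parts $T_1$ and $T_2$. If the types of $v$ and $v'$ are in different parts, these vertices are adjacent. If both types are in $T_1$, say, then $v$ and $v'$ come from $X(gA_{T_1})$. The threshold restricts to this coset, and we conclude by induction. If $T$ is irreducible and spherical, we apply Lemma~\ref{lem:spherical}.

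In the remaining case, there is $\delta\in\R^T$ with $\delta>0$ and $C_T\delta\le0$. Extend it by zero on $\partial T$. To a vertex $u$ of type $t$ that is not non-positive, assign the following \emph{height}. If the highest $l$ with $x_l(u)\ne0$ exceeds $L$, the height is $(l,\,x_l(u)/\delta_t)$. Otherwise it is $(L,\,(x_L(u)-z_t)/\delta_t)$. The second entry is always positive, and the possible heights are well-ordered lexicographically.

Suppose that there is no non-positive path from $v$ to $v'$. Choose a path whose largest height $(L^*,\lambda)$ is minimal. Let $z^*=\lambda\delta$ if $L^*>L$, and $z^*=z+\lambda\delta$ if $L^*=L$. Then $(L^*,z^*)$ is a threshold. With respect to it, the path is non-positive and both endpoints are negative. By the first part of the proof, we can replace the path by one that is negative with respect to $(L^*,z^*)$. All heights on the new path are smaller than $(L^*,\lambda)$, which is a contradiction.
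\end{proof}

We draw two consequences. The first is the analogue, for layer functions, of the detection of the identity by a framing projective in \cite{O3}.

\begin{corollary}\label{cor:identity}
Suppose that $J=\varnothing$, $x_0(1)=\alpha_o$, and $x_l(1)=0$ for $l\ne0$. If $x_l(g)=x_l(1)$ for all $l$, then $g=1$.
\end{corollary}

\begin{proof}
For $T\subseteq S$, let $z$ be equal to $1$ at $o$, to $\epsilon$ on $T$, and to $0$ elsewhere. Since $a_{to}>0$ for all $t$, the pair $(0,z)$ is a threshold for $A_T$ when $\epsilon>0$ is small. For small $\epsilon$, a vertex $v$ is negative if and only if $x_l(v)=0$ for all $l\ge0$.

The vertices $A_{T\setminus t}$ are negative, and we claim that there are no others. For $|T|=1$, this is Theorem~\ref{thm:connectivity}. In general, the claim for $T\setminus t$ shows that every negative neighbor of $A_{T\setminus t}$ has the form $A_{T\setminus r}$. The claim for $T$ then follows from Theorem~\ref{thm:connectivity}.

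If $g\in A_T$ satisfies the hypothesis, then $gA_{T\setminus t}$ is negative, so $g\in A_{T\setminus t}$. Starting with $T=S$ and repeating, we get $g=1$.
\end{proof}

\begin{corollary}\label{cor:fixed}
Suppose that $S$ is irreducible and indefinite, and that $J$ generates a finite subgroup of $W_\Gamma$. Suppose also that the $o$-coordinate of $x_l$ is $1$ for $l=0$, and $0$ otherwise. Then
\[ H=\{h\in A\mid x_l(hg)=x_l(g)\text{ for all }g\in A\text{ and }l\in\Z\} \]
is contained in a proper parabolic subgroup.
\end{corollary}

\begin{proof}
Fix $\delta>0$ with $C_S\delta<0$. Let $L\ge0$ be minimal such that some vertex $v$ of $X(A)$ has $x_l(v)=0$ for all $l>L$. Let $\mu_t\in[0,\infty]$ be the minimum of $x_L(v)$ over all such vertices of type $t$.

We first find a threshold $(L,z)$ with $(Cz)_t<0$ and $z_t<\mu_t$ for all $t\in S$. If $L>0$, all $\mu_t$ are positive, and we take $z=\epsilon\delta$. Suppose that $L=0$, and let $T=\{t\in S\mid I_t\subseteq J\}$. The group $W_T$ is finite, because weighting exhibits it as a quotient of a subgroup of the group generated by $J$. So there is a positive vector $\eta\in\R^S$ with $(C_S\eta)_t>0$ for all $t\in T$: take $1$ outside $T$, and a large multiple of $C_T^{-1}(1,\dotsc,1)$ on $T$. Since $a_{so}>0$ for $s\notin T$, we can take $z=\alpha_o-\epsilon\eta$.

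The conditions on the coordinates $z_t$ are open. So we may assume that the finite numbers among the $(\mu_t-z_t)/\delta_t$ are distinct. For a suitable $\lambda>0$, the threshold $(L,z+\lambda\delta)$ then has negative vertices of exactly one type. Adjacent vertices have different types, so Theorem~\ref{thm:connectivity} shows that there is only one negative vertex $gA_{S\setminus t}$. It is fixed by $H$, and so $H\subseteq gA_{S\setminus t}g^{-1}$.
\end{proof}

\section{Construction of the building}\label{sec:building}

In this section, we let $A$ act on a polynomial ring, and then on a building defined over its field of fractions.

Let $\tilde{\mathfrak n}$ be the positive part of the symmetric Kac--Moody algebra of $\tilde\Gamma$ over $\Q$, and let $\tilde U$ be the associated pro-unipotent group. For a vertex $i$, let $u_i(\cdot)$ be the root subgroup, and let $\tilde U^i$ be its normal complement. The kernel of the corresponding additive character $f_i$ of $\tilde U$ is $\tilde U^i$.

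The coordinate ring $\Q[\tilde U]$ is a polynomial ring. Its dual canonical basis is indexed by the crystal $B(\infty)$, whose weights we take to be non-negative. We use the usual notation $\tilde e_i,\tilde f_i,\varepsilon_i$, together with the starred versions. Saito's reflection $\mathcal S_i$ is a bijection from $\{\varepsilon_i^*=0\}$ to $\{\varepsilon_i=0\}$, and it acts on weights by the simple reflection at $i$. Set
\[ \Sigma_i(b)=\mathcal S_i\big((\tilde e_i^*)^{\varepsilon_i^*(b)}b\big). \]

Let $\tilde\O=\bigotimes_{l\in\Z}\Q[\tilde U]$. We call its factors \emph{layers}, and we write $f_{i,l}$ for the copy of $f_i$ in layer $l$. Let $\hat B$ be the set of sequences $\bb=(b_l)_{l\in\Z}$ in $B(\infty)$ that have weight zero for all but finitely many $l$. Let $P(\bb)\in\tilde\O$ be the product of the corresponding dual canonical basis elements.

The following is the specialization at $q=1$ of the results of \cite{K1} and \cite[Section 3]{K2} on bosonic extensions.

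\begin{theorem}[Kashiwara--Kim--Oh--Park]\label{thm:kkop}
There are algebra automorphisms $\mathsf T_i$ of $\tilde\O$ satisfying the braid relations, and a basis $\{G(\bb)\}_{\bb\in\hat B}$, with the following properties.
\begin{enumerate}[(a)]
\item $\mathsf T_i(f_{i,l})=f_{i,l+1}$. If $F$ lies in layer $l$ and is invariant under left translation by $u_i(\cdot)$, then $\mathsf T_iF$ lies in layer $l$, and
\[ (\mathsf T_iF)(v\,u_i(c))=F(n_i^{-1}vn_i)\quad\text{for }v\in\tilde U^i, \]
where $n_i$ is a standard lift of the simple reflection.
\item $G(\bb)-P(\bb)$ is a linear combination of elements $P(\bb')$ with $\bb'<\bb$, for a certain partial order on $\hat B$. We have $G(\bb)=P(\bb)$ if $\bb$ is concentrated in one layer.
\item $\mathsf T_i^{-1}G(\bb)=G(\bb')$, where $b'_l=\tilde f_i^{\,\varepsilon_i^*(b_{l+1})}\Sigma_i(b_l)$.
\end{enumerate}
\end{theorem}

In \cite{K2}, the second part of (a) is stated by saying that $\mathsf T_i$ agrees with Lusztig's symmetry on a subalgebra of each layer. That symmetry preserves Lusztig's form \cite[Chapter 38]{Lus} and specializes to conjugation by $n_i$, which gives the formula above. The choice of left and right depends on the identification with $\Q[\tilde U]$, and can be reversed by the anti-automorphism that fixes the Chevalley generators.

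Through the homomorphism $A\to A_\Gamma$, the group $A$ acts on $\tilde\O$ and on $\hat B$.

\begin{lemma}\label{lem:crystal}
Let $\bb\in\hat B$, and let $x_l(g)$ be the weighting of the weight of the $l$-th entry of $g^{-1}\bb$. Then $(x_l)$ is a layer function.
\end{lemma}

\begin{proof}
Property (L1) is clear, and (L2) follows from Theorem~\ref{thm:kkop}(c). For (L3), let $i\in I_t$ with $t\in T$. If the weights of the entries above $L$ vanish at $i$ and at its neighbors, then $\mathsf T_i^{-1}$ does not change these weights, and it replaces the $L$-th entry $b$ by $\Sigma_i(b)$.

By \cite{KS}, the elements $b\in B(\infty)$ index the irreducible components $\Lambda_b$ of the varieties of modules. We normalize this indexing so that $\varepsilon_i^*(b)$ is the dimension of the $i$-head of a general point of $\Lambda_b$. By \cite[Section 5]{BK} (see also \cite[Section 5]{BKT}), the functor $\Sigma_i$ takes a general point of $\Lambda_b$ to a general point of $\Lambda_{\Sigma_i(b)}$. Since $A_T^+$ is countable and $\C$ is not, a single module $M\in\Lambda_b$ is general for all $a\in A_T^+$.
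\end{proof}

Let $U$ and $\O\subseteq\tilde\O$ be the group and the ring defined by the unframed graph $\Gamma$. The ring $\O$ is stable under $\mathsf T_i$ for $i\in I$, and this action does not depend on $J$. Let $K$ be the field of fractions of $\O$. It is countable.

Let $\mathbf G$ be the minimal simply connected Kac--Moody group of $\Gamma$ over $K$. It has a BN-pair, with standard parabolic subgroups $\mathbf P_J$ for $J\subseteq I$; see \cite{AB,Mar}. Let $\B$ be the associated building. It is thick, countable, and of type $W_\Gamma$. Its chambers are the cosets of $\mathbf P_\varnothing$, and its residues of type $J$ are the cosets of $\mathbf P_J$. We denote the base chamber by $c_0$.

Let $V_J$ be the irreducible module, over $\Q$, whose highest weight takes the value $0$ on the simple coroots in $J$ and $1$ on the others. The stabilizer in $\mathbf G$ of the highest weight line of $K\otimes V_J$ is $\mathbf P_J$. So the residues of type $J$ can be identified with the lines in the orbit of this line.

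\begin{lemma}\label{lem:semilinear}
Let $J$ define the framing. The subspace of $\tilde\O$ that has $o$-degree $1$ in layer $0$, and $o$-degree $0$ in all other layers, is isomorphic to $\O\otimes V_J$. The element $f_{o,0}$ is a highest weight vector of $V_J$. For $i\in I$, $p\in\O$ and $\ell\in V_J$, we have
\[ \mathsf T_i(p\,\ell)=\mathsf T_i(p)\;u_i(-f_{i,0})\,n_i\,\ell. \]
\end{lemma}

\begin{proof}
The part of $\tilde{\mathfrak n}$ of $o$-degree $1$ is an integrable module for the unframed algebra, generated by the lowest weight vector $e_o$. Hence it is irreducible, and its graded dual is $V_J$. Modulo terms of $o$-degree at least $2$, an element of $\tilde U$ can be written uniquely as $u\exp(\xi)$, with $u\in U$ and $\xi$ of $o$-degree $1$. Regard $\ell\in V_J$ as the function $\langle\ell,\xi\rangle$ in layer $0$. This proves the first two statements.

The function $\ell$ is invariant under left translation by $U$, so Theorem~\ref{thm:kkop}(a) applies to it. Write $u\exp(\xi)=v\,u_i(c)$ with $v\in\tilde U^i$. Then $c$ is the value of $f_i$, and the $o$-degree $1$ part of $v$ is $u_i(c)\xi$. Therefore the value of $\mathsf T_i\ell$ at this point is
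\[ \langle\ell,\,n_i^{-1}u_i(c)\xi\rangle=\langle u_i(-c)\,n_i\,\ell,\,\xi\rangle. \qedhere \]
\end{proof}

\begin{theorem}[The building]\label{thm:building}
The group $A_\Gamma$, and hence $A$, acts on $\B$ by type-preserving automorphisms, with the following properties.
\begin{enumerate}[(a)]
\item For $i\in I$, the chamber $\sigma_ic_0$ is $i$-adjacent to $c_0$ and different from it.
\item The stabilizer of $c_0$ in $A$ is trivial.
\item Suppose that $S$ is irreducible and indefinite. Then the stabilizer in $A$ of any spherical residue has a finite-index subgroup contained in a proper parabolic subgroup.
\end{enumerate}
\end{theorem}

\begin{proof}
The automorphism $\mathsf T_i$ of $K$ induces an automorphism of $\mathbf G$ that preserves the BN-pair. So the formula
\[ \sigma_i(k\,\mathbf P_J)=u_i(-f_{i,0})\,n_i\,\mathsf T_i(k)\,\mathbf P_J\qquad(k\in\mathbf G) \]
defines a type-preserving automorphism of $\B$, which satisfies (a). By Lemma~\ref{lem:semilinear}, it permutes the residues of type $J$ in the same way as $\mathsf T_i$ permutes the corresponding lines of $K\otimes V_J$. Taking $J=\varnothing$, we see that the braid relations hold.

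The ring $\O$ is factorial, and its units are the non-zero rational numbers. So each line of $K\otimes V_J$ contains a vector $F\in\O\otimes V_J$ with coprime coordinates, which is unique up to a rational factor. An element of $A$ that fixes the line must multiply $F$ by a rational number.

For $c_0$, this vector is $f_{o,0}=G(\bb)$, where $\bb$ is concentrated in layer $0$. Since $A$ permutes the basis, an element that fixes $c_0$ fixes $\bb$. It is trivial by Lemma~\ref{lem:crystal} and Corollary~\ref{cor:identity}. This proves (b).

For (c), let $H$ be the stabilizer of a spherical residue of type $J$. We have $J\ne I$, since $W_\Gamma$ is infinite. Expand the corresponding vector $F$ in the basis $\{G(\bb)\}$. The group $H$ permutes the finitely many indices that occur, so a finite-index subgroup $H_0$ fixes all of them. Let $\bb$ be a maximal one. By Theorem~\ref{thm:kkop}(b), $P(\bb)$ occurs in the expansion of $F$ in the basis $\{P(\bb')\}$. Hence $\bb$ has $o$-degree $1$ in layer $0$, and $0$ in the other layers. Its layer function is invariant under $H_0$, and Corollary~\ref{cor:fixed} applies.
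\end{proof}

\section{Coxeter elements and acylindrical hyperbolicity}\label{sec:coxeter}

In this section, we describe how a Coxeter element acts on $\B$. Until Theorem~\ref{thm:ah}, we assume that $S$ is irreducible and indefinite.

The Davis realization $|\B|$ is a complete CAT(0) space \cite{Dav}, quasi-isometric to the set of chambers with the gallery distance. For each apartment and each chamber in it, there is a retraction onto the apartment centered at that chamber. It does not increase distances, and it preserves distances from the chamber. This holds for both metrics.

Let $\delta>0$ satisfy $C_S\delta<0$, and set $\delta'_i=d_i\delta_s$ for $i\in I_s$. Let $C_\Gamma$ be the Cartan matrix of $\Gamma$. By Definition~\ref{def:unfolding}(ii), we have $C_\Gamma\delta'<0$. So $W_\Gamma$ is irreducible and indefinite too.

Let $\gamma\in A$ be the product of the standard generators, in any order. Its image $w$ in $W_\Gamma$ is a Coxeter element. All powers of the defining word for $w$ are reduced \cite{Spe}. By Theorem~\ref{thm:building}(a), the chambers $c_k=\gamma^kc_0$, for $k\in\Z$, therefore lie on a bi-infinite minimal gallery. This gallery is contained in an apartment $\mathcal A$ \cite[Chapter 5]{AB}. We identify the chambers of $\mathcal A$ with $W_\Gamma$, so that $c_k$ corresponds to $w^k$.

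Recall that a subset of a metric space is \emph{contracting} if the balls disjoint from it have closest-point projections of uniformly bounded diameter. The next lemma is a case of a result of Caprace and Fujiwara \cite{CF}. We include the short passage from the apartment to the building.

\begin{lemma}\label{lem:contracting}
The orbits of $\langle\gamma\rangle$ in $|\B|$ are contracting quasi-geodesics.
\end{lemma}

\begin{proof}
The Coxeter element $w$ is a rank-one isometry of $|\mathcal A|$ \cite[Section 4]{CF}, so its axis $\ell$ is contracting in $|\mathcal A|$ \cite{BF}. The orbits of $\langle\gamma\rangle$ are at finite Hausdorff distance from $\ell$. Thus it is enough to show that $\ell$ is contracting in $|\B|$.

Let $\pi$ be the projection to $\ell$. By contraction \cite[Section 3]{BF}, there is $D>0$ such that the following hold for all $x,y\in|\mathcal A|$ and $m\in\ell$.
\begin{enumerate}[(i)]
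\item $d(x,m)\ge d(x,\pi x)+d(\pi x,m)-D$.
\item If $m$ lies between $\pi x$ and $\pi y$, at distance at least $D$ from both, then $d(x,y)\ge d(x,m)+d(m,y)-D$.
\end{enumerate}
Now let $x,y\in|\B|$ satisfy $d(x,y)\le d(x,\pi x)$, and suppose that $d(\pi x,\pi y)\ge6D$. Let $m$ be the midpoint of $\pi x$ and $\pi y$, and let $\rho$ be the retraction onto $\mathcal A$ centered at a chamber containing $m$. We have
\[ d(\rho x,\pi x)\le d(x,\pi x)\le d(x,m)=d(\rho x,m). \]
By (i), the point $q=\pi\rho x$ satisfies $d(q,\pi x)\le d(q,m)+D$. So $q$ is on the same side of $m$ as $\pi x$, at distance at least $D$ from $m$. The same argument applies to $y$. By (ii),
\[ d(x,m)\ge d(x,y)\ge d(\rho x,\rho y)\ge d(x,m)+d(m,y)-D. \]
Then $d(m,\pi y)\le d(m,y)\le D$, which is a contradiction.
\end{proof}

\begin{lemma}\label{lem:walls}
For every $r$ there is $N$ such that no wall of $\mathcal A$ is within distance $r$ of both $w^j$ and $w^k$ when $|j-k|\ge N$.
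\end{lemma}

\begin{proof}
Only finitely many walls are within distance $r$ of the identity. If the statement fails, one of them is within distance $r$ of infinitely many $w^k$. Two of its translates by powers of $w$ then coincide, so $w^n\beta=\beta$ for some root $\beta$ and some $n\ge1$.

The sign of $w^{-j}\beta$ records on which side of the wall the chamber $w^j$ lies. This sign is periodic in $j$, and it changes at most once because the gallery is minimal. So it is constant, say positive. The vector $\eta=\sum_{j=1}^nw^j\beta$ is then non-zero, non-negative, and fixed by $w$. A vector fixed by a Coxeter element is fixed by all simple reflections, so $C_\Gamma\eta=0$. This contradicts $\eta^{\mathsf t}C_\Gamma\delta'<0$.
\end{proof}

The following says that $\gamma$ satisfies the weak proper discontinuity (WPD) condition.

\begin{lemma}\label{lem:wpd}
For every $r$ there is $N$ such that only finitely many $g\in A$ move both $c_{-N}$ and $c_N$ by a gallery distance at most $r$.
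\end{lemma}

\begin{proof}
Choose $N$ as in Lemma~\ref{lem:walls} for the constant $r+|I|$, and let $g$ be such an element. Let $\rho$ be the retraction onto $\mathcal A$ centered at $c_0$. Then $u=\rho(gc_{-N})$ and $u'=\rho(gc_N)$ are within distance $r$ of $w^{-N}$ and $w^N$, respectively.

We claim that no wall separates $1$ from both $u$ and $u'$. Such a wall cannot separate $1$ from both $w^{-N}$ and $w^N$. By symmetry, assume that it does not separate $1$ from $w^N$. Then it separates $w^N$ from $u'$, so it is within distance $r$ of $w^N$. It also crosses a gallery that goes from $1$ through $w^{-1},\dotsc,w^{-N}$ to $u$. So it is within distance $r+|I|$ of some $w^k$ with $k\le0$. This contradicts the choice of $N$.

By the claim,
\[ d(gc_{-N},gc_N)\ge d(u,1)+d(1,u')=d(gc_{-N},c_0)+d(c_0,gc_N). \]
Hence $g^{-1}c_0$ lies on a minimal gallery from $c_{-N}$ to $c_N$. There are finitely many such galleries, since each is determined by its type. By Theorem~\ref{thm:building}(b), the chamber $g^{-1}c_0$ determines $g$.
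\end{proof}

\begin{theorem}[Acylindrical hyperbolicity]\label{thm:ah}
Every irreducible non-spherical Artin group is acylindrically hyperbolic. The quotient of any irreducible Artin group of rank at least two by its center is acylindrically hyperbolic.
\end{theorem}

\begin{proof}
Let $S$ be indefinite. If a group acts on a geodesic metric space and has a WPD element with contracting quasi-geodesic orbits, then it acts on a hyperbolic space in such a way that this element is loxodromic and WPD \cite[Theorem H]{BBF}. The group is then virtually cyclic or acylindrically hyperbolic \cite[Theorem 1.2]{Osi}. This applies to $A$ and $\gamma$, by Lemmas~\ref{lem:contracting} and~\ref{lem:wpd}. The group $A$ is not virtually cyclic, because its quotient $W$ is not.

The affine case is proved in \cite{Cal}. An acylindrically hyperbolic group has finite center, and its quotient by the center is again acylindrically hyperbolic \cite{Osi,MO}. For spherical groups, the second statement is proved in \cite{CW}.
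\end{proof}

\begin{corollary}\label{cor:ah}
Let $A$ be an irreducible non-spherical Artin group. Then every countable group embeds into a quotient of $A$. The reduced $C^*$-algebra of $A$ is simple and has a unique trace.
\end{corollary}

\begin{proof}
By \cite{DGO}, the first property holds for all acylindrically hyperbolic groups, and the second holds for those without non-trivial finite normal subgroups. Artin groups are torsion-free by \cite{O1}.
\end{proof}

\section{Exactness}\label{sec:exactness}

In this section, we use the action on $\B$ to argue by induction on the rank. A countable group is \emph{exact} if it acts amenably on some compact space. Exactness passes to subgroups, direct products, and groups containing an exact subgroup of finite index \cite[Chapter 5]{BO}. It implies the Novikov conjecture \cite{Hig}.

We need Ozawa's criterion, in the following form \cite[Proposition 5.2.1]{BO}. Let a countable group $H$ act on a countable set $\mathcal R$ with exact stabilizers. Suppose that, for every finite subset $E\subseteq H$ and every $\epsilon>0$, there is a Borel map $\zeta\colon\beta H\to\Prob(\mathcal R)$ such that
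\[ \|s\zeta_\omega-\zeta_{s\omega}\|_1\le\epsilon\quad\text{for all }s\in E\text{ and }\omega\in\beta H. \]
Then $H$ is exact. Here $\beta H$ is the Stone--\v Cech compactification.

The next lemma is related to results for cube complexes \cite{GN} and for locally finite buildings \cite{Lec}. The building $\B$ is not locally finite.

\begin{lemma}\label{lem:ozawa}
Let a countable group $H$ act by type-preserving automorphisms on a countable building of finite rank. If the stabilizers of all spherical residues are exact, then $H$ is exact.
\end{lemma}

\begin{proof}
Let $Y$ be the Davis realization and $\mathcal R$ the set of spherical residues. Fix $p\in Y$, a finite set $E\subseteq H$, and $\epsilon>0$. Choose $r$ with $d(p,sp)\le r$ for all $s\in E$.

The space $Y$ has finite asymptotic dimension \cite{DS}. So there are a radius $r'$ and finitely supported probability measures $\nu_y$, for $y\in Y$, with two properties: $\nu_y$ is supported within distance $r'$ of $y$, and $\|\nu_y-\nu_{y'}\|_1\le\epsilon$ whenever $d(y,y')\le r$. For $h\in H$, let $\eta_h=h\nu_{h^{-1}p}$. This measure is supported within distance $r'$ of $p$. For $s\in E$, we have
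\begin{equation}\label{eq:almost}
\|s\eta_h-\eta_{sh}\|_1=\|\nu_{h^{-1}p}-\nu_{h^{-1}s^{-1}p}\|_1\le\epsilon .
\end{equation}

Identify each point $y$ with the function $d(\cdot,y)^2$. Let $\Omega$ be the closure of the ball of radius $r+r'$ around $p$, in the topology of pointwise convergence. It is compact, and it is metrizable because $Y$ is separable and the functions are locally uniformly Lipschitz. Since $Y$ is CAT(0), every $f\in\Omega$ satisfies
\[ f(m)\le\tfrac12f(y)+\tfrac12f(y')-\tfrac14d(y,y')^2, \]
where $m$ is the midpoint of $y$ and $y'$. So all minimizing sequences of $f$ converge to the same point $\mu(f)\in Y$. The map $\mu$ is Borel. Indeed, it is the limit as $n\to\infty$ of the maps sending $f$ to the first point of a fixed dense sequence at which $f<\inf f+1/n$. Let $\theta(f)\in\mathcal R$ be the residue formed by the chambers that contain $\mu(f)$. Then $\theta$ is Borel, and $\theta(sf)=s\theta(f)$.

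The map $h\mapsto\eta_h$ extends to a weak-$*$ continuous map $\omega\mapsto\eta_\omega$ from $\beta H$ to $\Prob(\Omega)$. The total variation norm is weak-$*$ lower semicontinuous, so the bound in \eqref{eq:almost} holds with $\omega$ in place of $h$. The map $\zeta_\omega=\theta_*\eta_\omega$ is Borel and satisfies the hypothesis of Ozawa's criterion.
\end{proof}

\begin{theorem}[Exactness]\label{thm:exact}
Let $A$ be an Artin group. Suppose that $A_T$ is exact for every irreducible affine subset $T\subseteq S$. Then $A$ is exact.
\end{theorem}

\begin{proof}
We use induction on $|S|$. We may assume that $S$ is irreducible, since $A$ is the direct product of its irreducible components. Spherical Artin groups are linear \cite{CoW,Dig}, and linear groups are exact \cite{GHW}. The affine case is the hypothesis. If $S$ is indefinite, the proper parabolic subgroups are exact by induction. By Theorem~\ref{thm:building}(c), so are the stabilizers of the spherical residues of $\B$. Lemma~\ref{lem:ozawa} concludes the proof.
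\end{proof}

\begin{corollary}
Suppose that every irreducible affine subset of $S$ is of type $\tilde A_n$ or $\tilde C_n$. Then $A$ is exact and satisfies the Novikov conjecture. This holds in particular if $W$ is word-hyperbolic, or if all labels are at least $3$.
\end{corollary}

\begin{proof}
The Artin groups of types $\tilde A_n$ and $\tilde C_n$ embed into braid groups \cite{All}, so they are exact. A word-hyperbolic Coxeter group has no affine parabolic subgroup of rank at least $3$. If all labels are at least $3$, only the affine types $\tilde A_1$ and $\tilde A_2$ can occur.
\end{proof}

The proof of Corollary~\ref{cor:fixed} does not extend to an affine $S$ when $L>0$. In that case, the thresholds in layer $L$ are the multiples of a single vector and cannot be perturbed. One question therefore remains: in the affine case, is the stabilizer of every spherical residue of $\B$ virtually contained in a proper parabolic subgroup? A positive answer would show that all Artin groups are exact.

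\end{document}
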